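# The Verlinde formula and strange duality in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Verlinde formula and the vanishing of higher cohomology for parabolic vector bundles on every smooth projective curve, in every characteristic. For unmarked curves we also prove strange duality. The proofs rest on a residue identity without denominators, which expresses every cohomology class through determinantal theta functions. It follows that every three-point conformal block for SL(n) in characteristic p comes from McRae's integral intertwining operators. For every simple type other than A and C, we show that the Verlinde formula fails at the torsion primes.

## 1. Introduction

Let $C$ be a smooth connected projective curve of genus $g$ over an algebraically closed field $k$. Fix a finite set $I\subset C(k)$ and a line bundle $\Lambda$ of degree $d$. Let $\mathfrak X$ be the stack of rank $n$ bundles $E$ with an isomorphism $\det E\cong\Lambda$ and complete flags
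$$E_x=E_x^1\supset\dots\supset E_x^{n+1}=0\qquad(x\in I).$$
For a level $\ell\ge0$ and integers $\lambda_{x,1}\ge\dots\ge\lambda_{x,n}\ge\lambda_{x,1}-\ell$, put
$$L=\det R\Gamma(C,E)^{-\ell}\otimes\bigotimes_{x,i}(\operatorname{gr}^iE_x)^{\lambda_{x,i}}.$$
The sections of $L$ are the generalized theta functions, or conformal blocks.

### Previous results

Over $\mathbb C$, the dimension of $H^0(\mathfrak X,L)$ is given by the Verlinde formula [TUY, F1, BL, Pa], and Teleman proved that the higher cohomology vanishes [T1]. Strange duality was proved by Belkale for generic complex curves [Be] and by Marian and Oprea for all complex curves [MO].

In characteristic $p$, vanishing has been approached through Frobenius splitting. Mehta and Ramadas split the rank two moduli spaces for generic curves, with small primes excluded [MR]. The strongest result I know in arbitrary rank is due to Sun and Zhou [SZ]. It gives splitting, hence vanishing for ample line bundles, when **the curve and the marked points are generic and $p>3n$**.

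Faltings studied level one theta functions in positive characteristic [F2]. Griffin has developed a general theory of conformal blocks for modular vertex algebras [Gr]. Álvarez-Cónsul and King answered Seshadri's question, whether determinantal theta functions span in high degree, in characteristic zero. In characteristic $p$ their projective embedding by theta functions is known to be scheme-theoretic only on the stable locus [ACK, Corollary 7.15].

### New results

Theorems A, B and C impose no condition on the characteristic and no genericity on the curve.

**Theorem A.**

1. $H^i(\mathfrak X,L)=0$ for all $i>0$.
2. For $\ell\ge1$, the space $H^0(\mathfrak X,L)$ is spanned by the determinantal theta functions $\theta_Q$ of rank $\ell$ filtered bundles $Q$, defined in §2.
3. Suppose $(C,I,\Lambda)$ is lifted to a complete discrete valuation ring with residue field $k$. Then the sections of $L$ form a finite free module, whose formation commutes with passage to both fibres. In particular, $\dim H^0(\mathfrak X,L)$ is the complex Verlinde number.

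For example, if $I=\emptyset$ and $\Lambda=\mathcal O$, then in every characteristic
$$h^0(\mathfrak X,L)=\Big(\frac n{n+\ell}\Big)^g\sum_{\substack{S\subset\{1,\dots,n+\ell\}\\|S|=n}}\ \prod_{s\in S,\ t\notin S}\Big|2\sin\frac{\pi(s-t)}{n+\ell}\Big|^{g-1}.$$

**Theorem B (strange duality).** Let $I=\emptyset$, $\ell\ge1$ and $ne-\ell d=n\ell(g-1)$. Let $\mathcal M'$ be the stack of bundles $Q$ of rank $\ell$ and degree $e$. Fix $E_0\in\mathfrak X(k)$ and put $L'=\det R\Gamma(E_0^\vee\otimes Q)^{-1}$. The theta section, which vanishes where $\operatorname{Hom}(E,Q)\ne0$, induces an isomorphism
$$H^0(\mathcal M',L')^\vee\xrightarrow{\ \sim\ }H^0(\mathfrak X,L).$$

**Theorem C.** Let $g,n\ge2$. Let $M$ be the coarse moduli space of semistable rank $n$ bundles with determinant $\Lambda$, and let $\mathcal O_M(1)$ be the ample generator of its Picard group. For $m\ge0$, the higher cohomology of $\mathcal O_M(m)$ vanishes, and $h^0(\mathcal O_M(m))$ is the Verlinde number of level $mn/\gcd(n,d)$. For $m\ge1$ the $\theta_Q$ span the sections. They therefore give a closed immersion of $M$ for $m\gg0$.

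Now let $G$ be simple and simply connected, with highest root $\gamma$ and fundamental weights $\omega_i$. Write $\gamma^\vee=\sum a_i\alpha_i^\vee$. The primes dividing some $a_i$ are the torsion primes of $G$. Let $\mathcal B_k(\lambda,\mu,\nu)$ be the space of level $\ell$ three-point blocks on $\mathbb P^1_k$. Let $\mathcal I_{\mathbb Z}(\lambda,\mu,\nu)$ be McRae's lattice of integral intertwining operators. Both are recalled in §8.

**Theorem D.** There is a natural injection $\mathcal I_{\mathbb Z}\otimes k\to\mathcal B_k$.

1. For $G=SL_n$ it is always bijective.
2. If $p\mid a_i$, then at level $a_i$ the space $\mathcal B_k(\omega_i,\gamma,\omega_i^*)$ is zero in characteristic $0$ and nonzero in characteristic $p$.

Thus the Verlinde formula fails in characteristic $2$ for every simple type other than A and C. We do not decide type C, the non-torsion primes for the other groups, or Frobenius splitting.

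### Method

McRae [Mc] formulates integrality through correlation functions and checks it only on generators. Residue identities with integer coefficients then carry it to everything else.

Our argument, on curves of any genus, has a similar shape. Our generators are the $\theta_Q$, which visibly lift to characteristic zero. The main work is to find a residue identity that expresses every class through them.

The geometry of that identity comes from [Be, MO]. Suppose a bundle $V$ has finitely many subbundles $S_i$ of a given type, all reduced points of a Quot scheme of expected dimension zero. Then $\theta(S_i,V/S_j)\ne0$ exactly when $i=j$. Those papers combine such a configuration with the Verlinde formula. We use it instead to suggest a Lagrange interpolation formula,
$$s(E)=\sum_i s(S_i)\,\frac{\theta(E,V/S_i)}{\theta(S_i,V/S_i)}.$$
This display is only motivation. The precise version, (5.3), replaces the sum by a Grothendieck trace. It needs neither finiteness nor transversality, and it holds in every cohomological degree.

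## 2. Preliminaries

Removing a closed subset of codimension at least $c$ from a regular stack does not change the cohomology of a vector bundle in degrees $\le c-2$. Only finitely many Harder–Narasimhan strata have codimension less than $c$. So in any bounded range of degrees we may work on a quasi-compact open substack. In particular, flat base change and the Künneth formula apply to our stacks.

### Filtered bundles

A *filtered bundle* is a vector bundle $V$ with filtrations $V_x=V_x^1\supset\dots\supset V_x^{n+1}=0$ for $x\in I$. Steps may repeat. In families, the graded pieces are required to be locally free. The *type* of $V$ records its rank, its degree and the dimensions of its graded pieces.

Let $\mathcal Hom(E,V)\subset E^\vee\otimes V$ be the sheaf of filtration-preserving maps. It is a vector bundle, and its formation commutes with base change. In the K-group of the base,
$$[R\Gamma\mathcal Hom(E,V)]=[R\Gamma(E^\vee\otimes V)]-\sum_{x\in I}\sum_{i>j}[\operatorname{gr}^iE_x]^\vee[\operatorname{gr}^jV_x].\tag{2.1}$$
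Write $\chi(E,V)$ for its rank, which depends only on the types, and put
$$\Theta(E,V)=\det R\Gamma\mathcal Hom(E,V)^{-1}.$$
Extend both biadditively to formal differences of filtered bundles.

If $\chi(E,V)=0$, the complex $R\Gamma\mathcal Hom(E,V)$ is locally represented by a square matrix. Its determinant is a canonical section $\theta(E,V)$ of $\Theta(E,V)$. This section vanishes exactly where there is a nonzero filtered map $E\to V$. We write $\theta_Q=\theta(\cdot,Q)$.

### The line bundle $L$

The scalars $\mu_n$ act on $L$ with weight $-\ell d+\sum\lambda_{x,i}$. If this is nonzero modulo $n$, all cohomology of $L$ vanishes, over any base. We therefore assume that it is zero modulo $n$.

Let $\alpha$ be the type of the bundles in $\mathfrak X$. For $\ell\ge1$, define a type $\beta$ of rank $\ell$ by the graded dimensions
$$\lambda_{x,1}-\lambda_{x,2},\ \dots,\ \lambda_{x,n-1}-\lambda_{x,n},\ \ \ell-\lambda_{x,1}+\lambda_{x,n}.$$
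Its degree $e$ is chosen so that
$$\chi(\alpha,\beta)=ne-\ell d+n\ell(1-g)-\sum_{x,i}(\lambda_{x,1}-\lambda_{x,i})=0.$$
Our congruence makes $e$ an integer.

For any fixed $Q$ of type $\beta$ we have $\Theta(\cdot,Q)\cong L$ on $\mathfrak X$. Indeed, $[Q]-\ell[\mathcal O]$ is a combination of classes of points, and each $\det E_y$ is trivial on $\mathfrak X$. With Serre duality this gives $\det R\Gamma(E^\vee\otimes Q)\cong\det R\Gamma(E)^\ell$. The local terms of (2.1) contribute $\bigotimes(\operatorname{gr}^iE_x)^{\lambda_{x,i}-\lambda_{x,1}}$.

Fix $Q_0$ of type $\beta$ that is a direct sum of filtered line bundles. Let $\mathcal M$ be the stack of all filtered bundles of type $\alpha$. It is smooth, with tangent complex $R\Gamma\mathcal Hom(S,S)[1]$ at $S$. Let $J$ be the Jacobian, and put
$$u:\mathcal M\to J,\quad S\mapsto\det S\otimes\Lambda^{-1},\qquad X=u^{-1}(0).$$
The map $u$ is smooth, because the trace $H^1(S^\vee\otimes S)\to H^1(\mathcal O)$ is surjective.

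The map $\mathfrak X\to X$ is the $\mathbb G_m$-torsor of a line bundle on which scalars act with weight $n$. Scalars act trivially on $\Theta(\cdot,Q_0)$, so decomposing by scalar weight gives
$$H^i(\mathfrak X,L)=H^i(X,\Theta(\cdot,Q_0)).$$
From now on we work on $X$ and write $L=\Theta(\cdot,Q_0)$. For $\ell=0$ we take $L=\mathcal O$. Fix $E_0\in X(k)$.

### Dependence on determinants

Let $P$ be a Poincaré bundle on $C\times J$, normalized at a point of $C$. On $J\times J$ put $\mathcal P=\Theta(P_1-\mathcal O,P_2-\mathcal O)$. Up to inversion in one factor, this is the Poincaré bundle of the principal polarization. So it is trivial on both axes, and by [Mum, §13]
$$R\mathrm{pr}_{1*}\mathcal P\cong k(0)[-g].\tag{2.2}$$

The next lemma is a form of a standard property of the Deligne pairing [De].

**Lemma 1.** *Let $a,b$ be formal differences of families of filtered bundles over a smooth quasi-projective scheme $Y$, both of type zero. Then $\Theta(a,b)$ is the pullback of $\mathcal P$ by $(\det a,\det b):Y\to J\times J$.*

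*Proof.* Filter K-groups by codimension of support. This filtration is multiplicative [Fu, Example 15.1.5], and the determinant identifies $K^{\ge1}/K^{\ge2}$ with the Picard group. Pushing forward along $C$ maps $K^{\ge3}$ into $K^{\ge2}$.

The local terms of (2.1) are products of two rank zero classes, so they have trivial determinant. Modulo $K^{\ge2}(C\times Y)$ we have
$$a^\vee\equiv(P_{\det a}^{-1}-1)+a',\qquad b\equiv(P_{\det b}-1)+b',$$
where $a',b'$ are rank zero classes from $Y$. Multiplying gives a congruence modulo $K^{\ge3}$. By the projection formula, the terms containing $a'$ or $b'$ push forward into $K^{\ge2}(Y)$. The remaining term defines $\mathcal P$. ∎

## 3. Test varieties

We use the matrix divisors of [BGL] to detect cohomology classes on projective varieties.

**Lemma 2.** *For every $i_0$ there are a smooth connected projective variety $T_0$ and a morphism $f:T_0\to X$ such that:*

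1. *$f^*:H^i(X,L)\to H^i(T_0,f^*L)$ is injective for $i\le i_0$;*
2. *$H^i(T_0,\mathcal O)=0$ for $i>0$.*

*Proof.* Put $c=i_0+2$. Choose a quasi-compact open $X^\circ\subset X$ whose complement has codimension at least $c$. Fix distinct points $y_0,\dots,y_c$ of $C$. Take $m\gg0$, so that in particular
$$H^1\big(E^\vee(my_0-y_1-\dots-y_c)\big)=0\qquad(E\in X^\circ).$$
Put $U=\mathcal O(my_0)^n$. Let $T_0$ be the projective scheme of rank $n$ subsheaves $E\subset U$ with determinant class $\Lambda$, together with complete flags at $I$.

(1) The spaces $\operatorname{Hom}(E,U)$ form a vector bundle $\mathbb V\to X^\circ$, and $f^{-1}(X^\circ)$ is its open subset of injective maps. A non-injective map is singular at each of $y_1,\dots,y_c$. Evaluation at these points is surjective, so such maps have codimension at least $c$. For $i\le i_0$ we get
$$H^i(X,L)=H^i(X^\circ,L)\hookrightarrow H^i(\mathbb V,L)=H^i(f^{-1}(X^\circ),L),$$
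where the zero section splits the middle map. The composite factors through $f^*$.

(2) Flag bundles do not change the cohomology of $\mathcal O$, so we may assume $I=\emptyset$. Then $T_0$ is a fibre of the determinant map on the Quot scheme of quotients $\tau$ of $U$ of length $N=nm-d$. That Quot scheme is smooth of dimension $Nn$.

The differential of the determinant is
$$\operatorname{Hom}(E,\tau)\to H^1(E^\vee\otimes E)\to H^1(\mathcal O).$$
If it is not surjective, Serre duality gives a nonzero $\eta\in H^0(K_C)$ such that $\eta\cdot\mathrm{id}:E\to E\otimes K_C$ extends to $U$. Then $\eta$ kills $\tau$, so $N\le n(2g-2)$. Hence, for large $m$, the scheme $T_0$ is smooth of pure dimension $Nn-g$.

Taking the divisor of $\tau$ maps $T_0$ to a linear system $\mathbb P^{N-g}$. Each fibre is covered by an $N$-step tower of $\mathbb P^{n-1}$-bundles, so it has dimension at most $N(n-1)$. Every component of $T_0$ therefore dominates $\mathbb P^{N-g}$.

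The generic divisor is étale by Bertini's theorem. The generic fibre is then a Weil restriction of $\mathbb P^{n-1}$, which contains an affine space as a dense open subset. Thus $T_0$ is irreducible and rational. The groups $H^i(\mathcal O)$ are birational invariants of smooth projective varieties over any perfect field [CR]. This proves (2). ∎

The lemma already proves the vanishing in Theorem A for $\ell=0$.

The open subset $f^{-1}(X^\circ)$ is smooth and quasi-projective, and it has the same Picard group as $X$. The same construction works without fixing the determinant. So Lemma 1 also applies on products of these moduli stacks and smooth quasi-projective schemes.

## 4. A residue lemma

Let $\pi:Y\to W$ be a projective morphism of smooth quasi-projective schemes of the same pure dimension. Grothendieck duality [Ha] gives
$$\omega_\pi=\pi^!\mathcal O_W\cong\omega_Y\otimes\pi^*\omega_W^{-1}$$
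and a trace $\operatorname{Tr}:R\pi_*\omega_\pi\to\mathcal O_W$, compatible with flat base change. We do not assume that $\pi$ is finite, flat or dominant.

The following is a global form of the transformation law for residues.

**Lemma 3.** *Let $F$ and $G$ be vector bundles of rank $c$ on $Y$ and $W$ respectively. Let $y$ and $z$ be regular sections of them, with zero schemes $\Delta$ and $B$. Assume that:*

- *$\pi$ restricts to an isomorphism $\Delta\to B$;*
- *there is a map $a:F\to\pi^*G$ with $a(y)=\pi^*z$.*

*For a line bundle $\mathcal L$ on $W$, put $\mathcal E=\omega_\pi\otimes\det F\otimes\pi^*(\det G^{-1}\otimes\mathcal L)$. Then there is an isomorphism $\mathcal E|_\Delta\cong\mathcal L|_B$ under which*
$$\sigma|_\Delta=\operatorname{Tr}(\det a\cdot\sigma)|_B$$
*for all $m$ and all $\sigma\in H^m(Y,\mathcal E)$.*

*Proof.* Let $K(y)\to\mathcal O_\Delta$ and $K(z)\to\mathcal O_B$ be the Koszul resolutions. The exterior powers of $a^\vee$ form a chain map $\pi^*K(z)\to K(y)$. It represents the map $L\pi^*\mathcal O_B\to\mathcal O_\Delta$ adjoint to $\mathcal O_B\cong R\pi_*\mathcal O_\Delta$.

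Put $A=\det G^{-1}\otimes\mathcal L$, and consider
$$R\pi_*\mathcal Hom(K(y),\pi^!A)\longrightarrow\mathcal Hom(K(z),R\pi_*\pi^!A)\xrightarrow{\operatorname{Tr}}\mathcal Hom(K(z),A).$$
By adjunction, this composite is the duality isomorphism
$$R\pi_*R\mathcal Hom(\mathcal O_\Delta,\pi^!A)\cong R\mathcal Hom(R\pi_*\mathcal O_\Delta,A).$$

The two dual Koszul complexes have top terms $\mathcal E$ and $\mathcal L$, in degree $c$. They resolve $\mathcal E|_\Delta[-c]$ and $\mathcal L|_B[-c]$, so duality gives an isomorphism $\mathcal E|_\Delta\cong\mathcal L|_B$. The inclusions of the top terms induce restriction to $\Delta$ and to $B$. On the top terms, the composite above is multiplication by $\det a$ followed by the trace. Taking cohomology proves the formula. ∎

## 5. Proof of Theorem A

Assume $\ell\ge1$. Fix $i\ge0$ and take $f:T_0\to X$ from Lemma 2 with $i_0\ge i$. Let $E$ be the corresponding family. We write $L$ also for its pullbacks.

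Twisting one summand of $Q_0$ by $P$ gives a family $Q_w$, $w\in J$, with $\det Q_w=\det Q_0\otimes w$. Put
$$T=T_0\times J,\qquad V_T=E\oplus Q_w.$$

### Step 1. A versal family containing $V_T$

We construct a smooth connected quasi-projective $R$, a family $V$ of type $\alpha+\beta$ on it, and a map $j:T\to R$ with $j^*V\cong V_T$. The Kodaira–Spencer maps
$$T_rR\to H^1(\mathcal Hom(V_r,V_r))$$
will all be surjective.

Embed $T$ in a projective space $\mathbb P$, and fix an ample $\mathcal O_C(1)$. For $b\gg0$, the bundle $V_T\otimes(\mathcal O_C(b)\boxtimes\mathcal O_{\mathbb P}(b))$ is globally generated and has no $H^1$ along $C$. So $V_T\otimes\mathcal O_{\mathbb P}(b)$ is a quotient of some $\mathcal O_C(-b)^N$.

This defines a map from $T$ to the open part $R_0$ of the Quot scheme that parametrizes locally free quotients $U$ with $H^1(U(b))=0$. The scheme $R_0$ is smooth over the stack of vector bundles. On $R_0\times\mathbb P$ take the family $U\otimes\mathcal O_{\mathbb P}(-b)$, and form its bundle of filtrations of the required type. Let $R$ be the component containing the image of $T$.

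### Step 2. The scheme of subsheaves

Let $Z$ parametrize triples $(S,r,\varphi)$, where $S\in\mathcal M$, $r\in R$, and $\varphi:S\to V_r$ is a filtered map that is injective as a map of sheaves. It is a closed subscheme of a flag bundle over a relative Quot scheme. So the projection $\pi:Z\to R$ is projective.

**Claim.** *The map $Z\to\mathcal M$ is smooth of relative dimension $\dim R+\chi(\alpha,\alpha+\beta)$.*

Consider a small extension of Artin rings and a lift of $S$. Lift $r$ arbitrarily. The obstruction to lifting $\varphi$ lies in $H^1(\mathcal Hom(S,V))$. Changing the lift of $r$ changes the obstruction through
$$T_rR\to H^1(\mathcal Hom(V,V))\to H^1(\mathcal Hom(S,V)).$$
The first map is onto by Step 1. The second is onto because $\mathcal Hom(V,V)\to\mathcal Hom(S,V)$ has torsion cokernel. So the obstruction can be removed, which proves smoothness. The relative tangent space is an extension of the kernel of this composite by $H^0(\mathcal Hom(S,V))$. This gives the dimension and proves the claim.

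Since $\dim\mathcal M=-\chi(\alpha,\alpha)$ and $\chi(\alpha,\beta)=0$, the scheme $Z$ is smooth of pure dimension $\dim R$.

Next we compute $\omega_\pi$. Over a quasi-compact open of $\mathcal M\times R$ containing the image of $Z$, represent $R\Gamma\mathcal Hom(S,V)$ by vector bundles $A^0\to A^1$. Then $Z$ is open in the zero scheme of the induced section of $A^1$ on the total space of $A^0$. By the claim, it has the expected codimension. Adjunction and the formula $\omega_{\mathcal M}=\Theta(S,S)^{-1}$ give
$$\omega_\pi\cong\Theta(S,V-S).$$

Put $\mathcal K=\Theta(E_0,V-S)$ on $Z$. Define
$$\rho=\big(S,\ \det(V-S-Q_0)\big):Z\to\mathcal M\times J,$$
and on $\mathcal M\times J$ put
$$\mathcal N=\Theta(\cdot,Q_0)\otimes(u\times\mathrm{id})^*\mathcal P.$$
Apply Lemma 1 with $b=V-S-Q_0$, first for $a=S-E_0$ and then for $a=E-E_0$. We obtain
$$\omega_\pi\cong\rho^*\mathcal N\otimes\mathcal K\ \text{ on }Z,\qquad\Theta(E,V-S)\cong L\boxtimes\mathcal K\ \text{ on }T_0\times Z.\tag{5.1}$$

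The inclusion $E\subset E\oplus Q_w$ defines a map $\iota:T\to Z$. It satisfies $\pi\iota=j$ and $\rho\iota=f\times\mathrm{id}_J$.

### Step 3. The theta kernel

Choose an effective divisor $D$ on $C$ so large that $H^1(\mathcal Hom(E,U)(D))=0$ at all parameter values, for both $U=S$ and $U=V$. Define vector bundles
$$A^0_U=\Gamma\big(\mathcal Hom(E,U)(D)\big)\xrightarrow{\ \partial\ }A^1_U=\Gamma\big(\mathcal Hom(E,U)(D)|_D\big).$$
They live on $T_0\times Z$ for $U=S$, and on $T_0\times R$ for $U=V$. They compute $R\Gamma\mathcal Hom(E,U)$ after any base change.

The map $A_S^0\to A_V^0$ is injective on every fibre. Hence
$$F=\operatorname{coker}\big(A^0_S\to A^0_V\oplus A^1_S\big),\qquad\psi\mapsto(\psi,\partial\psi),$$
is a vector bundle. Put $G=A^1_V$, and define $a:F\to G$ by $a(\phi,\eta)=\partial\phi-\eta$, where $\eta$ is mapped into $A_V^1$.

The complex $F\to G$ computes the cohomology of $\mathcal Hom(E,V)/\mathcal Hom(E,S)$. Its terms have equal rank because $\chi(\alpha,\beta)=0$. So $\det a$ is a section of $\Theta(E,V-S)$. By (5.1) and Künneth, it is a finite sum
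$$\det a=\sum_b\theta_b\otimes\kappa_b,\qquad\theta_b\in H^0(T_0,L),\quad\kappa_b\in H^0(Z,\mathcal K),\tag{5.2}$$
and we take the $\kappa_b$ linearly independent.

**Claim.** *Each $\theta_b$ is a linear combination of sections $f^*\theta_Q$, with $Q$ a filtered bundle of type $\beta$.*

Since $Z$ is reduced, the $\theta_b$ lie in the span of the restrictions of $\det a$ to the slices $T_0\times\{\zeta\}$, for $\zeta\in Z(k)$. Fix $\zeta=(S\subset V)$.

Near $x\in I$, let $V^h\subset V$ consist of the sections whose value at $x$ lies in $V_x^h$, and define $S^h$ likewise. Since $E$ has a complete flag, the sheaf $\mathcal Hom(E,V)/\mathcal Hom(E,S)$ is locally $\bigoplus_{h=1}^nV^h/S^h$. Away from $I$ it is locally $(V/S)^{\oplus n}$.

If this sheaf has torsion, it has a nonzero section for every $E$, so $\det a$ vanishes on the slice. Otherwise $Q=V/S$ is locally free and $S^h=S\cap V^h$ for all $h$. With the quotient filtrations, $Q$ then has type $\beta$ and the sheaf is $\mathcal Hom(E,Q)$. The restriction of $\det a$ is a scalar multiple of $f^*\theta_Q$. This proves the claim.

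### Step 4. The interpolation identity

We have $\iota^*\rho^*\mathcal N\cong L$ on $T$. This isomorphism is unique up to a scalar, since $T$ is connected and projective.

**Proposition 4.** *For a suitable choice of that scalar, every $\sigma\in H^m(Z,\rho^*\mathcal N)$ satisfies*
$$\iota^*\sigma=\sum_b\theta_b\cdot j^*\operatorname{Tr}_\pi(\kappa_b\sigma)\qquad\text{in }H^m(T,L).\tag{5.3}$$
*Here $\operatorname{Tr}_\pi(\kappa_b\sigma)\in H^m(R,\mathcal O)$ is defined by means of (5.1).*

*Proof.* In the total space of $A_V^0$ over $T\times R$, let $W$ be the open subset where the tautological map $\phi:E\to V(D)$ is injective as a map of sheaves. Put $Y=W\times_RZ$. Since $W\to R$ is smooth, $Y$ and $W$ are smooth of the same dimension. The map $Y\to W$ is projective.

Let $z=\partial\phi$, a section of $G$ on $W$. Let $y$ be the class of $(\phi,0)$, a section of $F$ on $Y$. Then $a(y)$ is the pullback of $z$.

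The zero scheme $B$ of $z$ parametrizes injective filtered maps $E_t\to V_r$. Thus $B=T\times_{\mathcal M}Z$. By Step 2 it is smooth of dimension
$$\dim T+\dim R+\chi(\alpha,\alpha+\beta)=\dim W-\operatorname{rk}G.$$
So $z$ is a regular section.

The zero scheme $\Delta$ of $y$ is the locus where $\phi$ factors through a filtered map $\psi:E\to S$. This description holds on points with values in any scheme. Such a $\psi$ is injective on each curve, and $E$ and $S$ have the same type. So $\psi$ is an isomorphism of filtered bundles.

Consequently $S$ and its flags are determined by $\phi$, and $\Delta\to B$ is an isomorphism. In particular $\Delta$ has codimension $\operatorname{rk}F$ in $Y$, so $y$ is regular.

Apply Lemma 3 with $\mathcal L=L$. By (5.1), the bundle $\mathcal E$ is the pullback of $\rho^*\mathcal N$. By (5.2) and flat base change along $W\to R$,
$$\operatorname{Tr}_{Y/W}(\det a\cdot\sigma)=\sum_b\theta_b\cdot\operatorname{Tr}_\pi(\kappa_b\sigma),$$
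where all classes are pulled back to $Y$ or $W$. The lemma identifies the restriction of this class to $B$ with $\sigma|_\Delta$. Pulling back along $(\mathrm{id},\iota):T\to B\cong\Delta$ gives (5.3). ∎

### Step 5. Vanishing and spanning

By (2.2) and flat base change along $u$, the direct image of $\mathcal N$ on $\mathcal M$ is $L[-g]$, supported on $X$. Also $\mathcal N|_{X\times J}=L\boxtimes\mathcal O$. The top direct image $R^g$ commutes with base change. Hence restriction to $X\times J$, followed by a Künneth projection, is an isomorphism
$$H^{i+g}(\mathcal M\times J,\mathcal N)\xrightarrow{\sim}H^i(X,L)\otimes H^g(J,\mathcal O).$$

Let $s\in H^i(X,L)$, and let $\xi$ generate $H^g(J,\mathcal O)$. Let $\tilde s$ be the class corresponding to $s\otimes\xi$. Apply (5.3) to $\sigma=\rho^*\tilde s$.

The left side is $(f\times\mathrm{id})^*\tilde s$. Its Künneth component of bidegree $(i,g)$ is $f^*s\otimes\xi$. On the right side, Lemma 2(2) gives
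$$j^*\operatorname{Tr}_\pi(\kappa_b\sigma)\in H^{i+g}(T_0\times J,\mathcal O)=H^{i+g}(J,\mathcal O).$$

If $i>0$, this group is zero. Then $f^*s=0$, and so $s=0$.

If $i=0$, the group is $k\xi$. Then $f^*s$ is a linear combination of the $\theta_b$. By Step 3 and the injectivity of $f^*$, the section $s$ is a linear combination of the $\theta_Q$. This proves (1) and (2).

### Step 6. Integrality

Let $\mathfrak o$ be a complete discrete valuation ring with residue field $k$ and uniformizer $\varpi$, over which the data are lifted. The proof of Lemma 2(1) works over $\mathfrak o$: lift the points $y_h$ to sections, and apply the codimension bounds on both fibres. It embeds $H^i(X_{\mathfrak o},L)$ in the cohomology of a line bundle on a projective $\mathfrak o$-scheme. So these modules are finitely generated.

Now use the exact sequence
$$0\to L\xrightarrow{\varpi}L\to L|_{X_k}\to0.$$
By part (1) and Nakayama's lemma, $H^i(X_{\mathfrak o},L)=0$ for $i>0$. Hence $H^0(X_{\mathfrak o},L)$ is finite free, with reduction $H^0(X_k,L)$. It can be computed on a quasi-compact open, so it also commutes with inverting $\varpi$.

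In characteristic $p$, the data $(C,I,\Lambda)$ always lift to the Witt vectors of $k$. So $h^0(X,L)$ equals its value in characteristic zero, which is the Verlinde number. ∎

## 6. Proof of Theorem B

By Lemma 1, $\Theta(E,Q)\cong L\boxtimes L'$ on $X\times\mathcal M'$. The section $\theta$ therefore defines the map in Theorem B. That map sends evaluation at $Q$ to $\theta_Q$, so it is surjective by Theorem A(2). It remains to compare dimensions.

Let $u':\mathcal M'\to J$ send $Q$ to $\det Q\otimes\det Q_0^{-1}$, and put $X'=u'^{-1}(0)$. The base change of $u'$ along the isogeny $[\ell]:J\to J$ is $X'\times J$, which maps to $\mathcal M'$ by $(Q,w)\mapsto Q\otimes P_w$. By Lemma 1, the pullback of $L'$ is
$$\Theta(E_0\otimes P_w^{-1},Q)\cong L'|_{X'}\boxtimes A,\qquad A=\det R\Gamma(E_0^\vee\otimes Q_0\otimes P_w)^{-1}.$$
The bundle $A$ is algebraically equivalent to $n\ell$ times the principal polarization.

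Apply flat base change and Theorem A in rank $\ell$ and level $n$. The higher direct images of $L'$ under $u'$ vanish, and $\mathbb E=u'_*L'$ is a vector bundle with
$$[\ell]^*\mathbb E\cong H^0(X',L')\otimes A.$$
Therefore
$$\chi(\mathbb E)=\ell^{-2g}(n\ell)^g\,h^0(X',L').$$

We check that $\mathbb E$ has no higher cohomology, even when $p\mid\ell$. The bundle $\mathcal U=[\ell]_*\mathcal O$ is translation invariant. It is therefore an iterated extension of line bundles in $\operatorname{Pic}^0(J)$ [Muk, Theorem 4.17].

Suppose $i>0$ is maximal such that $H^i(\mathbb E\otimes N)\ne0$ for some $N\in\operatorname{Pic}^0(J)$. For a suitable $N'\in\operatorname{Pic}^0(J)$, the bundle $\mathcal U\otimes N'$ surjects onto $N$, with kernel another such iterated extension. By maximality of $i$, the group $H^i(\mathbb E\otimes N)$ is a quotient of
$$H^i(\mathbb E\otimes\mathcal U\otimes N')=H^0(X',L')\otimes H^i(A\otimes[\ell]^*N')=0.$$
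This is a contradiction.

Surjectivity of the duality map now gives
$$h^0(X,L)\le h^0(\mathcal M',L')=(n/\ell)^g\,h^0(X',L').$$
Exchange the two sides, using $\operatorname{Hom}(E,Q)=\operatorname{Hom}(Q^\vee,E^\vee)$. This gives $h^0(X',L')\le(\ell/n)^gh^0(X,L)$. Both inequalities are therefore equalities, and the duality map is bijective. ∎

## 7. Proof of Theorem C

Here $I=\emptyset$ and $g\ge2$. The next lemma is Teleman's quantization argument [T2]. We give the proof to show that it works in any characteristic.

**Lemma 5.** *For $\ell\ge0$ and all $i$, restriction $H^i(X,L)\to H^i(X^{ss},L)$ is an isomorphism.*

*Proof.* Let $\mathcal S$ be an unstable Harder–Narasimhan stratum. Let $E_1,\dots,E_r$ be the successive quotients, with ranks $n_a$ and slopes $\mu_1>\dots>\mu_r$. The stratum is smooth and quasi-compact. Its normal bundle $N$ is nonzero, and is filtered by the bundles $\operatorname{Ext}^1(E_a,E_b)$ with $a<b$.

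The local cohomology sheaf of $L$ along $\mathcal S$ has an exhaustive filtration with quotients
$$\mathcal F_h=L\otimes\det N\otimes(\operatorname{Sym}^hN^\vee)^\vee,\qquad h\ge0.$$
Only finitely many strata matter in each degree. It therefore suffices to show that $H^*(\mathcal S,\mathcal F_h)=0$.

Choose integers $w_1>\dots>w_r$. The Rees construction gives a morphism
$$\delta:[\mathbb A^1/\mathbb G_m]\times\mathcal S\to\mathcal S.$$
It is the identity at $t=1$. At $t=0$ it gives $\bigoplus E_a$, with weight $w_a$ on $E_a$. The coordinate $t$ has weight $-1$.

At $t=0$, the bundle $N$ has weights $w_b-w_a<0$, and $L$ has weight
$$\ell\sum_aw_an_a(d/n-\mu_a)\le0.$$
So all weights of $\mathcal F_h$ at $t=0$ are negative. The graded $\mathcal O_{\mathcal S}[t]$-module $\delta^*\mathcal F_h$ thus has no part of weight zero. Hence $\delta^*\mathcal F_h$ has no cohomology on $[\mathbb A^1/\mathbb G_m]\times\mathcal S$. The identity of $H^*(\mathcal S,\mathcal F_h)$ factors through that cohomology, by restriction to $t=1$. ∎

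Let $q:X^{ss}\to M$ be the natural map. Hoffmann proved in every characteristic that $\operatorname{Pic}M=\mathbb Z$, with ample generator the theta bundle of level $n/\gcd(n,d)$ [Ho].

Locally on $M$, the map $q$ has the form $[\operatorname{Spec}A/GL_N]\to\operatorname{Spec}A^{GL_N}$, with $A$ finitely generated. The algebra $H^*(GL_N,A)$ is finitely generated [TK]. So each sheaf $R^iq_*\mathcal O$ is coherent.

For $i>0$ and $m\gg0$, Serre vanishing, Lemma 5 and Theorem A give
$$H^0\big(M,R^iq_*\mathcal O\otimes\mathcal O_M(m)\big)=H^i\big(X^{ss},q^*\mathcal O_M(m)\big)=0.$$
Hence $Rq_*\mathcal O=\mathcal O_M$. It follows that, for every $m\ge0$, the cohomology of $\mathcal O_M(m)$ is that of $L$ on $X$ at level $mn/\gcd(n,d)$. Theorem C now follows from Theorem A. ∎

## 8. Integral intertwining operators and other groups

Let $V_{\lambda,\mathbb Z}=U_{\mathbb Z}(\mathfrak g)v_\lambda$ be the integral Weyl module, and put $V_\lambda=V_{\lambda,\mathbb Z}\otimes k$. All weights below are dominant of level at most $\ell$. Write $x_\gamma(s)=\sum s^je_\gamma^{(j)}$ for the root subgroup of $\gamma$.

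In $\mathrm{Bun}_G(\mathbb P^1)$ the trivial bundles form an open substack $BG$. Its complement is an irreducible divisor, whose generic point is the bundle of splitting type $\gamma^\vee$. The line bundle $\mathcal D$ of this divisor generates the Picard group, since $\operatorname{Pic}BG=0$. Define
$$\mathcal B_k(\lambda,\mu,\nu)=H^0\big(\mathrm{Bun}_G(\mathbb P^1),\ \mathcal D^\ell\otimes V^*_{\lambda,\infty}\otimes V^*_{\mu,1}\otimes V^*_{\nu,0}\big).$$
The last three factors are the bundles associated with the fibres at $\infty,1,0$. For $SL_n$, pushing forward along the flag varieties identifies this with the space in Theorem A for the dual weights.

**Proposition 6.** *The space $\mathcal B_k(\lambda,\mu,\nu)$ consists of the $G$-invariant trilinear forms $\Phi$ on $V_\lambda\times V_\mu\times V_\nu$ such that*
$$\Phi(v_\lambda,e_\gamma^{(j)}w,w')=0\quad\text{for all }w,w'\text{ and all }j>\ell-\langle\lambda,\gamma^\vee\rangle.\tag{8.1}$$

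*Proof.* Sections over $BG$ are the invariant forms $\Phi$. We must decide which of them extend across the divisor.

Pass to the stack of bundles with a Borel reduction at $\infty$, and replace $V^*_{\lambda,\infty}$ by the dual $\mathcal O(\lambda)$ of the highest weight line. This does not change the sections, because $H^0(G/B,\mathcal O(\lambda))=V_\lambda^*$.

Let $z$ be the coordinate on the curve. Modify the trivial bundle and its standard reduction at $\infty$ by $x_\gamma(sz)$. This family is induced from the root subgroup $SL_2$. There it is given by the lattices
$$\langle e_1,\ sze_1+e_2\rangle\supset\langle e_1,\ z^{-1}e_2\rangle$$
over $k[[z^{-1}]]$. The family extends over $\mathbb P^1_s$. At $s=\infty$ the bundle is $\mathcal O(1)\oplus\mathcal O(-1)$, the flag line lies in $\mathcal O(-1)$, and $1/s$ is the universal extension parameter.

At that point the root line bundles have degrees $\langle\alpha,\gamma^\vee\rangle$. These lie in $\{0,\pm1\}$ for roots $\alpha\ne\pm\gamma$. The Borel reduction is $s_\gamma B$, which contains all roots of negative degree. So the deformation space of the $G$-bundle with its reduction is $H^1(\mathcal O(-2))$, and the family is versal.

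Thus $\mathbb P^1_s$ maps smoothly to the stack, and its image meets the boundary divisor. A section extends across that divisor exactly when its pullback is regular at $s=\infty$.

On $\mathbb P^1_s$ the bundle $\mathcal D$ has degree $1$. The lattice description shows that $\mathcal O(\lambda)$ has degree $-\langle\lambda,\gamma^\vee\rangle$. The bundles attached to $1$ and $0$ are trivial. For finite $s$, the pulled-back section is
$$(w,w')\mapsto\Phi(v_\lambda,x_\gamma(-s)w,w').$$
It is regular at $\infty$ exactly when its degree in $s$ is at most $\ell-\langle\lambda,\gamma^\vee\rangle$. This is (8.1). ∎

Let $\mathcal I_{\mathbb Z}(\lambda,\mu,\nu)$ be the lattice of level $\ell$ intertwining operators whose correlation functions have integer coefficients on the natural integral forms of the three affine modules.

McRae's generator criterion computes this lattice [Mc, main theorem of §5]. It is the group of $U_{\mathbb Z}(\mathfrak g)$-invariant forms
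$$V_{\lambda,\mathbb Z}\times V_{\mu,\mathbb Z}\times V_{\nu,\mathbb Z}\to\mathbb Z$$
that satisfy (8.1) for $j=\ell-\langle\lambda,\gamma^\vee\rangle+1$. Since $\mathbb Z$ is torsion-free, such a form satisfies (8.1) for all larger $j$ as well.

**Proof of Theorem D.** By Proposition 6, reduction maps $\mathcal I_{\mathbb Z}\otimes k$ into $\mathcal B_k$. This map is injective, because $\mathcal I_{\mathbb Z}$ is saturated in the lattice of all trilinear forms. The rank of $\mathcal I_{\mathbb Z}$ is $\dim\mathcal B_{\mathbb C}$. Part (1) therefore follows from Theorem A.

For part (2), take $\lambda=\omega_i$ and $\ell=a_i\ge2$. All three weights have level at most $\ell$, and $\ell-\langle\lambda,\gamma^\vee\rangle=0$. The module $V_\gamma$ is $\operatorname{Lie}G$. Let $v_+$ be a highest weight vector of $V_{\omega_i}$, and $v_-$ a lowest weight vector of $V_{\omega_i^*}$.

*Characteristic zero.* The vector $v_+\otimes v_-$ generates $V_{\omega_i}\otimes V_{\omega_i^*}$. So a block $\Phi$ is determined by the functional $\phi(\xi)=\Phi(v_+,\xi,v_-)$, which vanishes on all root spaces.

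For $j\ne i$, the operator $f_j$ kills both $v_+$ and $v_-$. Invariance then gives $\phi(h_j)=0$. Condition (8.1) gives
$$0=\phi([e_\gamma,f_\gamma])=a_i\,\phi(h_i).$$
Hence $\Phi=0$.

*Characteristic $p\mid a_i$.* Let $\langle\ ,\ \rangle$ be the invariant pairing of $V_{\omega_i}$ with $V_{\omega_i^*}$, normalized by $\langle v_+,v_-\rangle=1$. Define
$$\Phi(v,\xi,v')=\langle\xi v,v'\rangle.$$
This form is invariant. It is nonzero because $\Phi(v_+,h_i,v_-)=1$.

Condition (8.1) says that $\Phi(v_+,x_\gamma(s)\xi-\xi,w')=0$ for all $s,\xi,w'$. The positive unipotent subgroup fixes $v_+$ and commutes with $x_\gamma(s)$, and its translates of $v_-$ span $V_{\omega_i^*}$. So it suffices to take $w'=v_-$.

The value is then $\omega_i$ applied to the Cartan component of $x_\gamma(s)\xi-\xi$. That component is a multiple of $h_\gamma$, and $\omega_i(h_\gamma)=a_i=0$ in $k$. Thus $\Phi$ is a nonzero block. ∎

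## References

[ACK] L. Álvarez-Cónsul, A. King, *A functorial construction of moduli of sheaves*, Invent. Math. 168 (2007).

[BL] A. Beauville, Y. Laszlo, *Conformal blocks and generalized theta functions*, Comm. Math. Phys. 164 (1994).

[Be] P. Belkale, *The strange duality conjecture for generic curves*, J. Amer. Math. Soc. 21 (2008).

[BGL] E. Bifet, F. Ghione, M. Letizia, *On the Abel–Jacobi map for divisors of higher rank on a curve*, Math. Ann. 299 (1994).

[CR] A. Chatzistamatiou, K. Rülling, *Higher direct images of the structure sheaf in positive characteristic*, Algebra Number Theory 5 (2011).

[De] P. Deligne, *Le déterminant de la cohomologie*, Contemp. Math. 67 (1987).

[F1] G. Faltings, *A proof for the Verlinde formula*, J. Algebraic Geom. 3 (1994).

[F2] G. Faltings, *Theta functions on moduli spaces of G-bundles*, J. Algebraic Geom. 18 (2009).

[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

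[Gr] C. Griffin, *Conformal blocks for modular vertex algebras*, arXiv:2609.38376.

[Ha] R. Hartshorne, *Residues and Duality*, Lecture Notes in Math. 20, Springer, 1966.

[Ho] N. Hoffmann, *The Picard group of a coarse moduli space of vector bundles in positive characteristic*, Cent. Eur. J. Math. 10 (2012).

[MO] A. Marian, D. Oprea, *The level-rank duality for non-abelian theta functions*, Invent. Math. 168 (2007).

[Mc] R. McRae, *Intertwining operators among modules for affine Lie algebra and lattice vertex operator algebras which respect integral forms*, arXiv preprint, October 2014.

[MR] V. B. Mehta, T. R. Ramadas, *Moduli of vector bundles, Frobenius splitting, and invariant theory*, Ann. of Math. 144 (1996).

[Muk] S. Mukai, *Semi-homogeneous vector bundles on an abelian variety*, J. Math. Kyoto Univ. 18 (1978).

[Mum] D. Mumford, *Abelian Varieties*, Oxford University Press, 1970.

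[Pa] C. Pauly, *Espaces de modules de fibrés paraboliques et blocs conformes*, Duke Math. J. 84 (1996).

[SZ] X. Sun, M. Zhou, *Frobenius splitting of moduli spaces of parabolic bundles*, arXiv:2305.09135.

[T1] C. Teleman, *Borel–Weil–Bott theory on the moduli stack of G-bundles over a curve*, Invent. Math. 134 (1998).

[T2] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).

[TK] A. Touzé, W. van der Kallen, *Bifunctor cohomology and cohomological finite generation for reductive groups*, Duke Math. J. 151 (2010).

[TUY] A. Tsuchiya, K. Ueno, Y. Yamada, *Conformal field theory on universal family of stable curves with gauge symmetries*, Adv. Stud. Pure Math. 19 (1989).
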